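# Exponentially Local Frustration-Free Decompositions of Gapped Quantum Spin Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the Hamiltonian of a gapped quantum spin chain can be written as a sum of positive terms that annihilate its ground states. We prove that it can, with exponentially decaying terms, for every translation-invariant finite-range chain whose translation-invariant ground states are mixtures of finitely many gapped ones. The main step is an operator version of the convexification that Na and Anitescu used for nonconvex dynamic programs. A second step removes the subexponential tails of the usual energy filter. It follows that the semidefinite lower bounds on the ground-state energy density converge exponentially, and that a unique gapped ground state is exponentially insensitive to arbitrary distant perturbations. Two solvable examples show that exponential decay is optimal and that a gap above a single ground state is not enough.

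## 1. Introduction

We consider a chain of $d$-level spins with formal Hamiltonian $H=\sum_{x\in\mathbb Z}h_x$. Here $h$ is a self-adjoint operator on finitely many sites and $h_x$ is its translate by $x$. Let $e$ be the ground-state energy per site. The terms of $H$ are not unique. If
$$h-e=k+Z-Z_1, \tag{1.1}$$
where $Z_1$ is the translate of $Z$ by one site, then the $Z$ terms telescope, and $\sum_xk_x$ is the same Hamiltonian up to a constant. We call (1.1) a *frustration-free decomposition* if $k\ge0$. Our question is the following:

> *Does a gapped chain have a frustration-free decomposition, and how fast can the tails of $k$ and $Z$ decay?*

Hastings [8] and Kitaev [11, Appendix D.1.2] used an energy filter to rewrite a gapped Hamiltonian as a sum of quasi-local terms that annihilate the ground state, approximately or exactly. This does not make the terms positive, and the exact version gives tail bounds that are weaker than exponential. Kitaev also gave a positive decomposition for free fermions. Sengoku, Po and Watanabe [19] developed the free-fermion construction with exponential tails. They found that the filtered terms have negative eigenvalues already for the Ising chain, and pointed out that the interacting case remains unproved.

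Swingle and McGreevy [20, Conjecture 2] record a related conjecture of Kitaev: a gapped phase with locally indistinguishable ground states has a gapped Hamiltonian $\sum_xM_x^*M_x$ in which each $M_x$ annihilates the ground states. If one may change the Hamiltonian and accepts subexponential tails, the absolute values of the filtered terms achieve this. The difficulty is to keep $H$ itself and to reach exponential decay.

The question also governs a standard numerical method. Optimizing a strictly local $Z$ in (1.1) is dual to minimizing the energy over locally consistent marginals on $\ell$ sites [13]. The general error bound for this semidefinite program is $O(1/\ell)$; see [7]. Recent convergence results for related hierarchies appear in [1, 12, 14]. To our knowledge, no exponential rate has been derived for general gapped chains.

We answer the question affirmatively, with exponential tails, for chains with finitely many gapped phases (Theorem 5.4). This includes unique gapped ground states, discrete symmetry breaking, and coexisting gapped phases. No weak coupling, solvability or finite-volume gap is assumed.

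The plan comes from Na and Anitescu [16], who build on Verschueren et al. [22]. They make every stage cost of a nonconvex dynamic program positive by adding telescoping terms. They first subtract a small multiple of the squared state and show that the shifted problem is still positive. They then bound the telescoping terms by steering the system to the origin. Here the squared state becomes an excitation density $n$, and steering becomes a quantum channel that cuts the chain and attaches a ground state. Their Riccati recursion has no direct analogue, because sets of self-adjoint operators need not have infima. We replace it by an average over windows.

Other ingredients have earlier sources. Gaussian filters are used as in [8, 9], and Lemma 3.3 is modeled on the proof of Kadison's transitivity theorem [10]. Exchanging a region between two copies of a ground state is used for invertible states in [3]. Relative bounds for operators that annihilate the ground state appear, for frustration-free models, in [5].

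**Notations:** $\mathcal A$ is the quasi-local C\*-algebra of the chain, $\mathcal A_X$ is the subalgebra supported in $X$, and $\mathcal A_r=\mathcal A_{[-r,r]}$. *Local* means finitely supported. We write $a_x$ for the translate of $a$, TI for translation-invariant, and $\Pi_r:\mathcal A\to\mathcal A_r$ for the normalized partial trace. A *channel* is a unital completely positive map. We omit representation symbols. The constants $C,\mu>0$ may change from line to line. They depend on the chain and on the locality constants of the operators involved, but not on positions, intervals, radii or test states.

**Structure of the paper:** Section 2 states the assumption and the known results we use. Section 3 constructs exact filters with exponential tails. Section 4 constructs the cutting channels and bounds their errors. Section 5 proves the main theorem and its consequences. Section 6 gives the examples, and section 7 concludes.

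## 2. Preliminaries

**Definition 2.1.** Let $\operatorname{tail}_z(a,r)=\operatorname{dist}(a,\mathcal A_{[z-r,z+r]})$. We say that $a$ is *$(C,\mu)$-localized at $z$* if $\|a\|\le C$ and $\operatorname{tail}_z(a,r)\le Ce^{-\mu r}$ for all $r\ge0$. It is *exponentially local* if this holds for some $C,\mu>0$. We write $a\sim b$ if $a-b=Z-Z_1$ for an exponentially local $Z=Z^*$.

We use the following elementary facts.

- $\|a-\Pi_ra\|\le2\operatorname{tail}_0(a,r)$.
- Exponential locality is preserved, with uniform constants, by sums, products, adjoints, exponentials and positive square roots. For square roots use $\|a^{1/2}-b^{1/2}\|\le\|a-b\|^{1/2}$.
- If $a$ is $(C,\mu)$-localized and $\|a\|\le\epsilon$, then $a$ is $(\sqrt{C\epsilon},\mu/2)$-localized.
- If $a=a^*$ is exponentially local and $w$ is real and exponentially decaying, then $\sum_jw(j)a_j\sim\big(\sum_jw(j)\big)a$.

Put $\mathcal La=\sum_x[h_x,a]$ and $e=\min\{\nu(h):\nu\text{ a TI state}\}$. A state $\omega$ is a *ground state* if $\omega(a^*\mathcal La)\ge0$ for all local $a$. It is *gapped*, with gap $\gamma>0$, if
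$$\omega(a^*\mathcal La)\ge\gamma\big(\omega(a^*a)-|\omega(a)|^2\big)\qquad\text{for all local }a.$$

**Assumption 2.2.** There are distinct gapped ground states $\omega_1,\dots,\omega_m$, permuted by the translations, such that every TI ground state is a convex combination of them. We denote a common gap by $\gamma$.

**Theorem 2.3 (Known results).** *The following hold for every TI finite-range chain. In (iii)–(v), $\omega$ is a gapped ground state, with GNS space $\mathcal H$ and cyclic vector $\Omega$.*

*(i) A TI state $\nu$ is a ground state if and only if $\nu(h)=e$.*

*(ii) There is $v>0$ such that the dynamics $\tau_t$ satisfies $\operatorname{tail}_0(\tau_t(a),r)\le C_ae^{v|t|-r}$ for each local $a$.*

*(iii) The GNS representation is faithful and irreducible. The dynamics is implemented by a self-adjoint $H\ge\gamma(1-|\Omega\rangle\langle\Omega|)$. The vectors $a\Omega$ with $a$ local form a core, and $Ha\Omega=(\mathcal La)\Omega$.*

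*(iv) If $r\geq 1$, $a\in\mathcal A_r$ and $b$ is supported outside $[-r-s,r+s]$, then $|\omega(ab)-\omega(a)\omega(b)|\le Cr\|a\|\|b\|e^{-\mu s}$.*

*(v) For each $x$ there is a factorization $\mathcal H=\mathcal H_{\le x}\otimes\mathcal H_{>x}$ in which the two half-chain algebras act on the respective factors.*

*Proof.* See [4, Sections 5.3.3 and 6.2.7] for (i) and (iii), [9, 17] for the Lieb–Robinson bound (ii) and the clustering bound (iv), and [15] for the split property (v). ∎

We make one reduction. Let $p$ be a common period of the $\omega_\alpha$, and merge $p$ sites into one. A decomposition for the merged chain gives one for the original chain, since $h_0+\dots+h_{p-1}\sim ph$ and $Z-Z_p\sim0$. The translation average of a $p$-periodic ground state is a TI ground state. After subtracting a constant from $h$, we may therefore assume:
$$\text{each }\omega_\alpha\text{ is TI},\qquad e=0,\qquad \nu\le p\sum_\alpha\omega_\alpha\ \text{ for every TI ground state }\nu. \tag{2.1}$$

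Let $\Omega_\alpha$ and $H_\alpha$ be the GNS vector and Hamiltonian of $\omega_\alpha$. The $\omega_\alpha$ are linearly independent. Indeed, choose a local $a$ for which the numbers $\omega_\alpha(a)$ are distinct. Evaluating a linear relation on products of distant translates of $a$ gives, by (iv), a Vandermonde system.

**Definition 2.4.** A self-adjoint $b\in\mathcal A$ is *$\alpha$-null* if $b\Omega_\alpha=0$. It is *null* if it is $\alpha$-null for every $\alpha$.

A channel $\Phi$ with $\omega_\alpha\circ\Phi=\omega_\alpha$ maps $\alpha$-null operators to $\alpha$-null operators, because $\Phi(b)^2\le\Phi(b^2)$.

For $r\geq1$ we have $\|\mathcal La\|\le Cr\|a\|$ on $\mathcal A_r$. Hence $\mathcal L\Pi_ra\to\mathcal La$ for exponentially local $a$. Since $H_\alpha$ is closed, every null $b\sim h$ satisfies
$$H_\alpha a\Omega_\alpha=\sum_z[b_z,a]\Omega_\alpha=\sum_zb_za\Omega_\alpha\qquad(a\text{ exponentially local}). \tag{2.2}$$

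## 3. Filtering procedure with exponential tails

A nonzero filter with compactly supported Fourier transform cannot decay exponentially. We use Gaussian filters, which give only approximate identities, and correct the errors afterwards.

For an integer $r\ge1$, let $f_r$ be the centered Gaussian density of variance $r/v^2$. Its Fourier transform is $\hat f_r(E)=e^{-rE^2/(2v^2)}$. Suppose that $a(t)$ is continuous, $\|a(t)\|\le C(1+|t|)$, and $\operatorname{tail}_0(a(t),r)\le Ce^{v|t|-r}$. Define
$$\langle a(t)\rangle_r=\Pi_r\int f_r(t)a(t)\,dt\in\mathcal A_r.$$
Since $\int f_r(t)e^{v|t|}dt\le2e^{r/2}$,
$$\|\langle a(t)\rangle_r\|\le Cr,\qquad\Big\|\langle a(t)\rangle_r-\int f_r(t)a(t)\,dt\Big\|\le Ce^{-r/2}. \tag{3.1}$$

For example, choose local self-adjoint $a^\alpha$ with $\omega_\beta(a^\alpha)=\delta_{\alpha\beta}$, and put $w^\alpha(r)=\langle\tau_t(a^\alpha)\rangle_r$. These operators are uniformly bounded, and the gap gives
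$$w^\alpha(r)\Omega_\beta=\hat f_r(H_\beta)a^\alpha\Omega_\beta+O(e^{-r/2})=\delta_{\alpha\beta}\Omega_\beta+O(e^{-\mu r}). \tag{3.2}$$

The correction uses operators that turn a small expectation into a small norm.

**Definition 3.1.** For a finite family $\mathcal F$ of states, let $\|a\|_{\mathcal F}=\max_{\omega\in\mathcal F}\omega(a^*a)^{1/2}$. We say that $\mathcal F$ *has testers* if there are an integer $K\ge2$ and operators $P(r)\in\mathcal A_{Kr}$, $r\ge1$, such that
$$\|1-P(r)\|_{\mathcal F}\le Ce^{-\mu r},\qquad\|aP(r)\|\le C\|a\|_{\mathcal F}\quad\text{for all }a\in\mathcal A_r.$$

Taking $a=1$ shows that testers are uniformly bounded.

**Lemma 3.2.** *A single gapped ground state has testers. So does the family $\{\omega_1,\dots,\omega_m\}$.*

*Proof.* For a single state write $\mathcal H=\mathcal H_1\otimes\mathcal H_2\otimes\mathcal H_3$. The factors belong to $[-r,r]$, the rest of $[-Kr,Kr]$, and the outside. Expand observables in matrix units of $\mathcal A_r$ and use Theorem 2.3(iv). For a large fixed $K$, the reduced density matrices of $\Omega$ satisfy
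$$\|\rho_{13}-\rho_1\otimes\rho_3\|_1\le Cr\,d^{4r+2}e^{-\mu(K-1)r}\le Ce^{-2r}.$$

These matrices have finite rank. Choose purifications $\phi\in\mathcal H_1\otimes\mathcal K$ of $\rho_1$ and $\phi'\in\mathcal K'\otimes\mathcal H_3$ of $\rho_3$, with $\dim\mathcal K'\ge\dim\mathcal H_2$. By Uhlmann's theorem [21], there is an isometry $U:\mathcal H_2\to\mathcal K\otimes\mathcal K'$ with
$$\|U\Omega-\phi\otimes\phi'\|^2\le\|\rho_{13}-\rho_1\otimes\rho_3\|_1.$$
Set $P(r)=U^*(|\phi\rangle\langle\phi|\otimes1)U\in\mathcal A_{Kr}$. Then $\|(1-P(r))\Omega\|\le Ce^{-r}$. Each $a\in\mathcal A_r$ commutes with $U$, so $\|aP(r)\|\le\|a\phi\|=\|a\Omega\|$.

For the family, let $P^\alpha(r)$ be testers for $\omega_\alpha$. By (3.2), $\sum_\alpha P^\alpha(r)w^\alpha(r)$ has both required properties. ∎

**Lemma 3.3 (Correction).** *Let $\mathcal F$ and $\mathcal G$ have testers, and put $N(c)=\|c\|_{\mathcal F}+\|c^*\|_{\mathcal G}$. Suppose that $a(r)\in\mathcal A_r$ satisfy*
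$$\|a(r)\|\le Cr,\qquad N\big(a(r+1)-a(r)\big)\le Ce^{-\mu r}.$$
*Then there is an exponentially local $a$ with $N(a(r)-a)\to0$.*

*Proof.* Take a common $K$ and put $r_j=K^j$. Let $P^{(j)}$ and $Q^{(j)}$ be the testers of $\mathcal F$ and $\mathcal G$ at radius $r_j$. Starting from $c^{(0)}=a(1)$, define
$$\begin{aligned}
b^{(j)}&=c^{(j)}-(1-Q^{(j)})^*c^{(j)}(1-P^{(j)}),\\
c^{(j+1)}&=(1-Q^{(j)})^*c^{(j)}(1-P^{(j)})+a(r_{j+1})-a(r_j).
\end{aligned}$$
By induction, $c^{(j)}\in\mathcal A_{r_j}$ and $\|c^{(j)}\|\le C^{j+1}$. The first tester property and the hypothesis give
$$N(c^{(j+1)})\le C^{j+1}e^{-\mu r_j}.$$

We have $b^{(j)}=c^{(j)}P^{(j)}+Q^{(j)*}c^{(j)}(1-P^{(j)})$. The second tester property therefore gives
$$\|b^{(j)}\|\le CN(c^{(j)})\le C^{j+1}e^{-\mu r_{j+1}/K^2}.$$
Now $b^{(j)}\in\mathcal A_{r_{j+1}}$, and $C^{j+1}$ is a fixed power of $r_{j+1}$. Hence $a=\sum_jb^{(j)}$ is exponentially local. Finally $a(r_j)=\sum_{i<j}b^{(i)}+c^{(j)}$, so $N(a(r_j)-a)\to0$. The sequence $a(r)$ is Cauchy for $N$, which completes the proof. ∎

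If $\mathcal F=\mathcal G$ and the $a(r)$ are self-adjoint, we may replace $a$ by its self-adjoint part.

We will also apply the lemma to two copies of a phase $\alpha$. By Theorem 2.3(v), there is a unitary involution $S_x$ on $\mathcal H\otimes\mathcal H$ that exchanges the two factors $\mathcal H_{>x}$. Conjugation by $S_x$ is the automorphism of $\mathcal A\otimes\mathcal A$ that exchanges the copies at all sites to the right of $x$. It preserves supports. Put $\Theta=\Omega_\alpha\otimes\Omega_\alpha$. If $\rho$ is the density matrix of $\Omega_\alpha$ on $\mathcal H_{>x}$, then
$$\eta:=\langle\Theta,S_x\Theta\rangle=\operatorname{tr}\rho^2>0. \tag{3.3}$$
By irreducibility, $S_x$ is the only unitary that implements this automorphism and has positive expectation in $\Theta$. Thus $S_x$ is the translate of $S_0$.

**Proposition 3.4.** *There exist the following exponentially local operators.*

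*(i) Operators $\chi^\alpha\ge0$ with $\sum_\alpha\chi^\alpha=1$ and $\chi^\alpha\Omega_\beta=\delta_{\alpha\beta}\Omega_\beta$.*

*(ii) A null operator $\hat h\sim h$.*

*(iii) For each $\alpha$, an operator $B\in\mathcal A\otimes\mathcal A$ with $B\Theta=S_0\Theta$ and $B^*S_0\Theta=\Theta$.*

*Proof.* In (i) and (ii) we use Lemma 3.3 with $\mathcal F=\mathcal G=\{\omega_1,\dots,\omega_m\}$.

(i) By (3.2), there are exponentially local self-adjoint $w^\alpha$ with $w^\alpha\Omega_\beta=\delta_{\alpha\beta}\Omega_\beta$. Let $c^1=1$ and $c^{\alpha+1}=\cos(\pi w^\alpha/2)c^\alpha$. Take
$$\chi^\alpha=(c^\alpha)^*\sin^2(\pi w^\alpha/2)\,c^\alpha\quad(\alpha<m),\qquad\chi^m=(c^m)^*c^m.$$

(ii) The current $J=i\sum_{x<0\le y}[h_x,h_y]$ is local and self-adjoint, and $i\mathcal Lh=J-J_1$. Put $Y(r)=\langle\int_0^t\tau_s(J)\,ds\rangle_r$. Then
$$h+Y(r)-Y(r)_1=\int f_r(t)\tau_t(h)\,dt+O(e^{-r/2}).$$
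Applied to $\Omega_\alpha$, the right side tends to $\omega_\alpha(h)\Omega_\alpha=0$. Moreover,
$$Y(r)\Omega_\alpha=\frac{\hat f_r(H_\alpha)-1}{iH_\alpha}J\Omega_\alpha+O(e^{-r/2}),$$
where the fraction is zero on $\Omega_\alpha$. By the gap, this converges exponentially. Lemma 3.3 gives an exponentially local $Y=Y^*$ with $(Y(r)-Y)\Omega_\alpha\to0$. The same holds for the translates, since $\omega_\alpha$ is TI. Take $\hat h=h+Y-Y_1$.

(iii) Let $\mathbf H=H_\alpha\otimes1+1\otimes H_\alpha$. The exchange changes only the finitely many terms of the doubled interaction that cross the cut. By irreducibility, a generator is determined by its dynamics up to a scalar. Hence $S_0\mathbf HS_0=\mathbf H+V$ for a local $V=V^*$.

The unitary $\Gamma(t)=S_0e^{it\mathbf H}S_0e^{-it\mathbf H}$ solves $\dot\Gamma=i\Gamma\,(\tau_t\otimes\tau_t)(V)$, so it lies in $\mathcal A\otimes\mathcal A$. Truncating the generator of this equation shows that $\operatorname{tail}_0(\Gamma(t),r)\le Ce^{v|t|-r}$. We have
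$$\Gamma(t)\Theta=S_0e^{it\mathbf H}S_0\Theta,\qquad\Gamma(t)^*S_0\Theta=e^{it\mathbf H}S_0\Theta.$$
By (3.1), (3.3) and the gap of $\mathbf H$, the operators $B(r)=\eta^{-1}\langle\Gamma(t)\rangle_r$ satisfy both required identities up to $O(e^{-\mu r})$. The state of $\Theta$ has testers $P(r)$ by Lemma 3.2, and the state of $S_0\Theta$ has testers $S_0P(r)S_0$. Apply Lemma 3.3 to these two states. ∎

## 4. Uniform bounds for cutting the chain

We first work in a fixed phase $\alpha$. Let $\mathcal B=\mathcal A\otimes\mathcal A\otimes\mathcal Q$, where $\mathcal Q$ is a chain of qubits with all-zero state $\zeta$. We regard $\mathcal B$ as one chain. Write
$$a'=a\otimes1\otimes1,\qquad a''=1\otimes a\otimes1,\qquad\mathbb E=\mathrm{id}\otimes\omega_\alpha\otimes\zeta:\mathcal B\to\mathcal A.$$
Let $\Xi$ be the GNS vector of $\omega_\alpha\otimes\omega_\alpha\otimes\zeta$.

Using the qubit at site $0$, put
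$$X=B\otimes|1\rangle\langle0|+B^*\otimes|0\rangle\langle1|,\qquad u=-i\big(|0\rangle\langle1|+|1\rangle\langle0|\big)e^{i\pi X/2}.$$
The self-adjoint operator $X$ exchanges $\Theta\otimes|0\rangle$ and $S_0\Theta\otimes|1\rangle$. Thus $u$ is an exponentially local unitary, and $u_x\Xi=S_x\Xi$ for all $x$. In particular, the automorphism
$$\theta_x(c)=u_x^*(S_xcS_x)u_x$$
of $\mathcal B$ preserves the state of $\Xi$.

For $I=(x,y]$, let $S_I=S_yS_x$ be the local unitary that exchanges the copies on $I$. Put
$$G_I=u_y^*S_Iu_x,\qquad g_j=G_{\{j\}}.$$
Then $G_I\Xi=\Xi$ and $G_I=g_y\cdots g_{x+1}$.

**Definition 4.1.** The *excitation density* of phase $\alpha$ is $n^\alpha=\mathbb E\big((g_0-1)^*(g_0-1)\big)$. Its *cutting channels* are
$$\Phi^\alpha_{I}(a)=\mathbb E(G_I^*a''G_I)\ \ \text{for }I=(x,y],\qquad\Phi^\alpha_{(x,\infty)}(a)=\mathbb E\,\theta_x(a''),\qquad\Phi^\alpha_{(-\infty,y]}(a)=\mathbb E\,\theta_y(a').$$

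All these channels preserve $\omega_\alpha$. The operator $n^\alpha$ is positive, exponentially local and $\alpha$-null. From $G_I-1=\sum_{j\in I}g_y\cdots g_{j+1}(g_j-1)$ we get
$$\mathbb E\big((G_I-1)^*(G_I-1)\big)\le|I|\sum_{j\in I}n^\alpha_j. \tag{4.1}$$
For any state $\nu$ and finite $I$, the Cauchy–Schwarz inequality for $\nu\circ\mathbb E$ then gives
$$|\nu(\Phi^\alpha_I(a))-\omega_\alpha(a)|\le2\|a\|\Big(|I|\sum_{j\in I}\nu(n_j^\alpha)\Big)^{1/2}. \tag{4.2}$$

The next lemma says that $\Phi^\alpha_I$ keeps a state inside $I$ and replaces it by $\omega_\alpha$ outside. We write $D_I(z)$ for the distance from $z$ to the nearest finite endpoint of $I$.

**Lemma 4.2.** *Let $I$ be a finite interval or a half-line. Put $R=\Phi^\alpha_I(a)-a$ if $z\in I$, and $R=\Phi^\alpha_I(a)-\omega_\alpha(a)$ otherwise.*

*(i) For $0\le s<D_I(z)$, we have $\|R\|\le2\operatorname{tail}_z(a,s)+C\|a\|e^{-\mu(D_I(z)-s)}$.*

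*(ii) If $a$ is $(C_0,\mu_0)$-localized at $z$, then $R$ is $(Ce^{-\mu D_I(z)},\mu)$-localized at $z$.*

*Proof.* (i) Replacing $a$ by a best approximation in $\mathcal A_{[z-s,z+s]}$ costs the first term. The unitaries $u_x,u_y$ commute with operators supported there, up to the second term. With these unitaries removed, $R$ vanishes.

(ii) Conjugation by $u_x$ or $u_x^*$ preserves localization at $z$, uniformly in $x$. To see this, let $c$ be localized at $z$ and fix a radius $r$. If $|x-z|\le r/2$, truncate both $u_x$ and $c$ to $[z-r,z+r]$. Otherwise $\|[u_x,c]\|\le Ce^{-\mu r}$. The exchanges and $\mathbb E$ preserve supports, so $R$ is $(C,\mu)$-localized at $z$. By (i) with $s=D_I(z)/2$, its norm is at most $Ce^{-\mu D_I(z)}$. Combining the two bounds proves the claim. ∎

We now show that the excitation density dominates every localized null operator. It is essential that the bound has no additive constant.

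**Lemma 4.3.** *If $b$ is $\alpha$-null and $(\epsilon,\mu_0)$-localized at $z$, then*
$$\pm b\le C\epsilon\sum_je^{-\mu|j-z|}n^\alpha_j,$$
*where $C$ and $\mu$ depend only on $\mu_0$ and the chain.*

*Proof.* Take $z=0$ and $\epsilon=1$. If $c$ is $\alpha$-null, then $\mathbb E(c''A)=\mathbb E(Ac'')=0$ for all $A\in\mathcal B$. Hence $\Phi^\alpha_I(c)=\mathbb E\big((G_I-1)^*c''(G_I-1)\big)$ for finite $I$, and (4.1) gives
$$\pm\Phi^\alpha_I(c)\le\|c\|\,|I|\sum_{j\in I}n_j^\alpha. \tag{4.3}$$

Let $r_i=4^i$ and $I_i=(-r_i,r_i]$. Define $b^{(0)}=b$ and $b^{(i+1)}=b^{(i)}-\Phi^\alpha_{I_i}(b^{(i)})$. These operators are $\alpha$-null, and $\|b^{(i)}\|\le2^i$. For $s\ge r_l$ we have $\operatorname{tail}_0(G_{I_l},s)\le Ce^{-\mu(s-r_l)}$, so
$$\operatorname{tail}_0(b^{(l+1)},s)\le2\operatorname{tail}_0(b^{(l)},s)+C2^le^{-\mu(s-r_l)}.$$
Iterating over $l<i$ with the fixed radius $s=r_i/2$ gives
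$$\operatorname{tail}_0(b^{(i)},r_i/2)\le C(i+1)2^ie^{-\mu r_i/4}.$$

By Lemma 4.2(i), $\|b^{(i+1)}\|$ obeys a bound of the same form. After decreasing $\mu$, we have $\|b^{(i)}\|\le Ce^{-\mu r_i}$. Therefore $b=\sum_i\Phi^\alpha_{I_i}(b^{(i)})$. Apply (4.3) to each term. The total coefficient of $n_j^\alpha$ is at most $C\sum_{i:\,r_i\ge|j|}r_ie^{-\mu r_i}$, which decays exponentially in $|j|$. ∎

To treat all phases together, define
$$n=\sum_\alpha\Big(\chi^\alpha n^\alpha\chi^\alpha+(\chi^\alpha-\chi^\alpha_1)^2\Big).$$
This operator is positive, exponentially local and null. Its second term detects domain walls. If $m=1$, then $n=n^1$.

**Corollary 4.4.** *For null $b$, Lemma 4.3 holds with $n$ in place of $n^\alpha$.*

*Proof.* Take $z=0$ and $\epsilon=1$. The operator $|b|$ is null and $(C,\mu_0/2)$-localized. Since $\sum_\alpha\chi^\alpha=1$,
$$\pm b\le|b|\le m\sum_\alpha\chi^\alpha|b|\chi^\alpha\le C\sum_{\alpha,j}e^{-\mu|j|}\chi^\alpha n_j^\alpha\chi^\alpha.$$
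Writing $\chi^\alpha-\chi^\alpha_j$ as a telescoping sum gives
$$\chi^\alpha n^\alpha_j\chi^\alpha\le2\chi^\alpha_jn^\alpha_j\chi^\alpha_j+2\|n^\alpha\|(\chi^\alpha-\chi^\alpha_j)^2\le C(1+|j|)\sum_{|i|\le|j|}n_i.$$
Summing over $j$ proves the claim. ∎

**Definition 4.5.** The *sector* $\mathcal S_{\alpha\beta}$ is the set of states $\psi$ with
$$\sum_{j\le0}\psi(n_j^\alpha)+\sum_{j\ge0}\psi(n_j^\beta)<\infty.$$

This sector contains the product of $\omega_\alpha$ on the left half-line and $\omega_\beta$ on the right. By (4.2) and Lemma 4.2(i), each $\psi\in\mathcal S_{\alpha\beta}$ satisfies
$$\lim_{z\to-\infty}\psi(a_z)=\omega_\alpha(a),\qquad\lim_{z\to+\infty}\psi(a_z)=\omega_\beta(a)\qquad(a\in\mathcal A). \tag{4.4}$$

We can now cut an arbitrary state, by measuring the phase at the cut and attaching the matching ground state. For a half-line $I$ with endpoint $x$, put
$$\Phi_I(a)=\sum_\alpha(\chi_x^\alpha)^{1/2}\,\Phi_I^\alpha(a)\,(\chi_x^\alpha)^{1/2}. \tag{4.5}$$
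For $I=(x,y]$, put $\Phi_I=\Phi_{(x,\infty)}\circ\Phi_{(-\infty,y]}$. These channels preserve every $\omega_\alpha$.

**Lemma 4.6.** *Let $I=(x,y]$.*

*(i) For each exponentially local null $b$ there are $C,\mu$, independent of $I$ and $z$, such that*
$$\pm\big(\Phi_I(b_z)-\mathbf 1_I(z)b_z\big)\le Ce^{-\mu D_I(z)}(W_x+W_y),\qquad W=\sum_je^{-\mu|j|}n_j.$$

*(ii) For every state $\nu$, the state $\nu\circ\Phi_I$ is a convex combination of states in the sectors.*

*Proof.* (i) First let $I$ be a half-line with endpoint $x$, and put $R=\Phi_I(b_z)-\mathbf 1_I(z)b_z$. This operator is null. We have $\|[b_z,(\chi^\alpha_x)^{1/2}]\|\le Ce^{-\mu|z-x|}$ and $\omega_\alpha(b)=0$. Lemma 4.2 therefore gives $\|R\|\le Ce^{-\mu|z-x|}$.

Every factor in the definition of $R$ is localized at $x$ or at $z$, so $\operatorname{tail}_x(R,r)\le Ce^{-\mu(r-|z-x|)}$. The geometric mean of the two bounds, with weights $2/3$ and $1/3$, shows that $R$ is $(Ce^{-\mu|z-x|/3},\mu/3)$-localized at $x$. By Corollary 4.4, with a smaller $\mu$,
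$$\pm R\le Ce^{-\mu|z-x|}W_x.$$

Choose $\mu$ so that this holds for both $b$ and $n$. The estimate for $n$ implies $\Phi_{(x,\infty)}(W_y)\le W_y+CW_x$. Now apply the positive map $\Phi_{(x,\infty)}$ to the estimate for $(-\infty,y]$, and use the estimate for $(x,\infty)$.

(ii) Expanding both sums (4.5) writes $\nu\circ\Phi_I$ as a sum of positive functionals $\psi_{\alpha\beta}$. Here $\alpha$ is the index at $x$ and $\beta$ is the index at $y$.

As $j\to+\infty$, the norm of $\Phi^\beta_{(-\infty,y]}(n_j^\beta)$ decays exponentially, and so does $\psi_{\alpha\beta}(n_j^\beta)$.

As $j\to-\infty$, the operator $\Phi_{(-\infty,y]}(n^\alpha_j)$ is exponentially close to $n_j^\alpha$. Each of its positive summands is therefore at most $n_j^\alpha$ plus an exponentially small constant. The norm of $\Phi^\alpha_{(x,\infty)}(n_j^\alpha)$ decays exponentially, and hence so does $\psi_{\alpha\beta}(n_j^\alpha)$. Thus $\psi_{\alpha\beta}$ is a nonnegative multiple of a state in $\mathcal S_{\alpha\beta}$. ∎

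## 5. Convexification and exponential decay

For a null $b\sim h$ and a state $\psi$ in a sector, define the energy
$$\mathcal E_b(\psi)=\sum_z\psi(b_z).$$
The series converges absolutely by Lemma 4.3. We first transfer lower bounds on $H_\alpha$ to this energy.

**Lemma 5.1.** *Let $b\sim h$ be null.*

*(i) $\sum_{z\in I}b_z\ge-C$ for all finite intervals $I$.*

*(ii) If $c=c^*\in\mathcal A$ and $H_\alpha\ge c$, then $\mathcal E_b(\psi)\ge\psi(c)$ for all $\psi\in\mathcal S_{\alpha\alpha}$.*

*Proof.* Suppose $H_\alpha\ge c$. Let $a$ be local, and put $\xi=G_Ia'\Xi$. The proof of (2.2) applies to the second copy in $\mathcal B$. It gives
$$\Big\langle a\Omega_\alpha,\sum_z\Phi^\alpha_I(b_z)\,a\Omega_\alpha\Big\rangle=\langle\xi,H_\alpha''\xi\rangle\ge\langle\xi,c''\xi\rangle=\langle a\Omega_\alpha,\Phi_I^\alpha(c)\,a\Omega_\alpha\rangle.$$
The series converges in norm by Lemma 4.2. Since the representation is faithful,
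$$\sum_{z\in I}b_z+\sum_zR(z)\ge\Phi_I^\alpha(c),\qquad R(z)=\Phi_I^\alpha(b_z)-\mathbf 1_I(z)b_z.$$
We have $\sum_z\|R(z)\|\le C$, so the choice $c=0$ proves (i).

For (ii), Lemmas 4.2(ii) and 4.3 give
$$\sum_z|\psi(R(z))|\le C\sum_je^{-\mu D_I(j)}\psi(n_j^\alpha).$$
Let $I$ increase to $\mathbb Z$. This bound tends to zero, and $\Phi^\alpha_I(c)\to c$ in norm. ∎

A domain wall may have negative energy for $\hat h$. We correct this by a telescoping term built from the minimal costs of passing between phases.

**Lemma 5.2.** *There is a null $\tilde h\sim h$ such that $\mathcal E_{\tilde h}\ge\gamma/m$ on $\mathcal S_{\alpha\beta}$ whenever $\alpha\ne\beta$.*

*Proof.* Let $E_{\alpha\beta}$ be the infimum of $\mathcal E_{\hat h}$ over $\mathcal S_{\alpha\beta}$. By Lemma 5.1, it is finite and $E_{\alpha\alpha}=0$. We claim that
$$E_{\alpha\kappa}\le E_{\alpha\beta}+E_{\beta\kappa},\qquad E_{\alpha\beta}+E_{\beta\alpha}\ge\gamma\quad(\alpha\ne\beta). \tag{5.1}$$

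Take $\psi\in\mathcal S_{\alpha\beta}$ and $\varphi\in\mathcal S_{\beta\kappa}$. By (4.4), the states $\psi^N(a)=\psi(a_N)$ and $\varphi^N(a)=\varphi(a_{-N})$ both converge weakly to $\omega_\beta$. Using the automorphism $\theta_0$ of phase $\beta$, join them into the state
$$\varrho^N(a)=(\psi^N\otimes\varphi^N\otimes\zeta)\big(\theta_0(a')\big).$$
Then $\varrho^N\to\omega_\beta$ weakly.

For exponentially local $a$, the operator $\theta_0(a_z')$ differs from $a_z'$ if $z\le0$, and from $a_z''$ if $z>0$, by at most $Ce^{-\mu|z|}$ in norm. Hence $\varrho^N\in\mathcal S_{\alpha\kappa}$. Each difference has zero expectation in $\omega_\beta\otimes\omega_\beta\otimes\zeta$. Dominated convergence therefore gives
$$\mathcal E_{\hat h}(\varrho^N)\to\mathcal E_{\hat h}(\psi)+\mathcal E_{\hat h}(\varphi).$$
This proves the first inequality in (5.1). If $\kappa=\alpha\ne\beta$, then $H_\alpha\ge\gamma\chi^\beta$. Lemma 5.1(ii) gives $\mathcal E_{\hat h}(\varrho^N)\ge\gamma\varrho^N(\chi^\beta)\to\gamma$, which proves the second.

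Now put
$$\lambda_\alpha=\frac1m\sum_\kappa E_{\kappa\alpha},\qquad\tilde h=\hat h+\sum_\alpha\lambda_\alpha(\chi^\alpha-\chi_1^\alpha).$$
This operator is null. By (4.4), on $\mathcal S_{\alpha\beta}$ we have
$$\mathcal E_{\tilde h}=\mathcal E_{\hat h}+\lambda_\alpha-\lambda_\beta\ge\frac1m\sum_\kappa(E_{\kappa\alpha}+E_{\alpha\beta}-E_{\kappa\beta}).$$
By (5.1), every summand is nonnegative. For $\alpha\neq\beta$, the summand with $\kappa=\beta$ is at least $\gamma$. ∎

The next lemma corresponds to the positivity of the shifted problem in [16].

**Lemma 5.3 (Shifted problem).** *For every $M>0$ and all sufficiently long finite intervals $I$, every state $\psi$ in every sector satisfies*
$$\mathcal E_{\tilde h}(\psi)\ge\frac M{|I|}\sum_{z\in I}\psi(n_z). \tag{5.2}$$

*Proof.* First consider states with $\mathcal E_{\tilde h}(\psi)\ge\gamma/m$. Suppose that (5.2) fails for such states along a sequence with $|I|\to\infty$. Their energies are then at most $M\|n\|$. Lemma 5.1(i), applied on both sides of $I$, gives
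$$\sum_{z\in I}\psi(\tilde h_z)\le M\|n\|+2C.$$
Let $\nu$ be a weak limit point of the states $a\mapsto|I|^{-1}\sum_{z\in I}\psi(a_z)$. It is TI and satisfies
$$\nu(h)=\nu(\tilde h)\le0,\qquad\nu(n)\ge\frac{\gamma}{mM}.$$
By Theorem 2.3(i), $\nu$ is a ground state. Then (2.1) forces $\nu(n)=0$, a contradiction.

By Lemma 5.2, this covers the sectors with $\alpha\ne\beta$. It also covers unit vectors $a\Omega_\alpha\perp\Omega_\alpha$ with $a$ local: their states lie in $\mathcal S_{\alpha\alpha}$ and have energy at least $\gamma$ by (2.2). Both $H_\alpha$ and $n_z$ annihilate $\Omega_\alpha$, and local vectors form a core. Hence $H_\alpha\ge M|I|^{-1}\sum_{z\in I}n_z$. Lemma 5.1(ii) extends (5.2) to all of $\mathcal S_{\alpha\alpha}$. ∎

Cutting out a window costs a multiple of $n$ that does not depend on its length. The gain $M$ in (5.2) can be made as large as we like. Comparing the two gives the main result.

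**Theorem 5.4 (Frustration-free decomposition with exponential tails).** *Under Assumption 2.2, there are exponentially local operators $Z=Z^*$ and $k\ge0$ such that*
$$h-e=k+Z-Z_1.$$
*Every $k_x$ annihilates every $\Omega_\alpha$, and $H_\alpha=\sum_xk_x$ on local vectors. Under the normalization (2.1), one can also arrange $k\ge\delta n$ for some $\delta>0$.*

*Proof.* We work under (2.1). Let $I=(x,y]$ have length $L$. Apply Lemma 4.6(i) to $\tilde h$ and $n$ with a common $\mu$, and sum over $z$. There are $C_1,C_2$, independent of $I$, such that $W_x+W_y\sim C_2n$ and
$$\sum_{z\in\mathbb Z}\Phi_I(\tilde h_z)\le\sum_{z\in I}\tilde h_z+C_1(W_x+W_y),\qquad\sum_{z\in I}\Phi_I(n_z)\ge\sum_{z\in I}n_z-C_1(W_x+W_y).$$

Set $M=2C_1C_2+1$. Then fix $L\ge M$ large enough for Lemma 5.3. By Lemma 4.6(ii), inequality (5.2) holds for $\psi=\nu\circ\Phi_I$, where $\nu$ is any state. Since $M/L\le1$, it follows that
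$$A:=\sum_{z\in I}\Big(\tilde h_z-\frac MLn_z\Big)+2C_1(W_x+W_y)\ge0.$$

The operator $A$ is exponentially local and null, and
$$A\sim Lh-Mn+2C_1C_2n=Lh-n.$$
Thus $k=(A+n)/L$ is null, $k\sim h$, and $k\ge n/L$. The identity for $H_\alpha$ is (2.2). ∎

**Remark 5.5.** The operators $M_x=k_x^{1/2}$ are exponentially local and annihilate the ground states. For these chains, the quasi-local form of the conjecture in [20] therefore holds with exponential tails, and $\sum_xM_x^*M_x$ is the original Hamiltonian.

We draw two consequences. When $m=1$, both use the following combination of (4.2) and Lemma 4.2(i): for any state $\nu$,
$$\max_{|j|\le\ell/2}\nu(n_j)\le Ce^{-\mu\ell}\quad\Longrightarrow\quad|\nu(a)-\omega_1(a)|\le C\|a\|e^{-\mu\ell}\quad(a\in\mathcal A_{\ell/4}), \tag{5.3}$$
with new constants on the right.

For $\ell\geq1$ with $h\in\mathcal A_\ell$, define
$$e_\ell=\min\{\rho(h):\ \rho\text{ a state on }\mathcal A_\ell,\ \ \rho(a)=\rho(a_1)\text{ for all }a\in\mathcal A_{[-\ell,\ell-1]}\}.$$
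This is a semidefinite program with a matrix variable of order $d^{2\ell+1}$.

**Corollary 5.6 (Convergence of the relaxation).** *Under Assumption 2.2, $0\le e-e_\ell\le Ce^{-\mu\ell}$. If $m=1$, every minimizer satisfies $|\rho(a)-\omega_1(a)|\le C\|a\|e^{-\mu\ell}$ for $a\in\mathcal A_{\ell/4}$.*

*Proof.* Restrictions of TI states are feasible, so $e_\ell\le e$. Extend a minimizer to a state $\nu$ on $\mathcal A$. It takes equal values on $\Pi_{\ell-1}Z$ and on its translate by one site. Evaluating (1.1) gives
$$e-e_\ell+\nu(k)\le4\operatorname{tail}_0(Z,\ell-1). \tag{5.4}$$
This proves the first claim, and also gives $\nu(n)\le Ce^{-\mu\ell}$ when $m=1$. The translates of $\Pi_{\ell/2}n$ by $|j|\le\ell/2$ have equal expectations, so (5.3) applies. ∎

The second consequence is the analogue of the sensitivity bound in [16]. It applies to ground states of any Hamiltonian that has the same terms as ours meeting $[-\ell,\ell]$, however large the change outside. A stretched-exponential bound was proved in [3], in any dimension, assuming frustration-freeness, invertibility and local indistinguishability; see also [6].

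**Corollary 5.7 (Exponential decay of sensitivity).** *Let Assumption 2.2 hold with $m=1$. If a state $\nu$ satisfies $\nu(a^*\mathcal La)\ge0$ for all $a\in\mathcal A_\ell$, then $|\nu(a)-\omega_1(a)|\le C\|a\|e^{-\mu\ell}$ for $a\in\mathcal A_{\ell/4}$.*

*Proof.* Let $I=(i-r,i+r]$ with $|i|\le\ell/2$ and $1\le r\le\ell/4$. The channel $\Psi_I(a)=\mathbb E(G_I^*a'G_I)$ preserves $\omega_1$. By the same proof, it satisfies Lemma 4.2 with the roles of $I$ and its complement exchanged.

Let $\mathcal L'$ denote $\mathcal L$ acting on the first copy, and let $c=\Pi_\ell G_I$. Expand $c$ in elementary tensors and diagonalize the Gram matrix of the remaining factors in the state $\omega_1\otimes\zeta$. This writes $\mathbb E(c^*\mathcal L'c)$ as a sum of terms $a^*\mathcal La$ with $a\in\mathcal A_\ell$. Also $\|G_I-c\|+\|\mathcal L'(G_I-c)\|\le Ce^{-\mu\ell}$ and $\|\mathcal L'c\|\le C\ell$. Therefore
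$$\sum_z\nu\big(\Psi_I(k_z)-k_z\big)=\nu\big(\mathbb E(G_I^*\mathcal L'G_I)\big)\ge-Ce^{-\mu\ell}.$$
Lemmas 4.2 and 4.3, together with $k\ge\delta n$, give
$$\delta\sum_{j\in I}\nu(n_j)\le C\sum_je^{-\mu D_I(j)}\nu(n_j)+Ce^{-\mu\ell}.$$

For $r>\ell/4$ this holds trivially if the last term is replaced by $Cr$. Multiply by $e^{-\epsilon r}$, where $0<\epsilon\le\mu/2$, and sum over $r\ge1$. With $T=\sum_je^{-\epsilon|j-i|}\nu(n_j)$, we obtain
$$\frac{\delta}{e^\epsilon-1}\,T\le C'T+C_\epsilon e^{-\epsilon\ell/8},$$
where $C'$ does not depend on $\epsilon$. For a small fixed $\epsilon$, this gives $\nu(n_i)\le T\le Ce^{-\epsilon\ell/8}$. Now apply (5.3). ∎

## 6. Examples

Inequality (5.4) holds for every decomposition (1.1) with $k\ge0$ and $Z\in\mathcal A$. Let $E_N$ be the ground energy on a ring of $N=2\ell+2$ sites. A TI ground state of the ring gives a feasible point for $e_\ell$. Hence
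$$4\operatorname{tail}_0(Z,\ell-1)\ge e-e_\ell\ge e-E_N/N. \tag{6.1}$$

**Exponential decay is optimal.** Consider the Ising chain $h^{(g)}=-\sigma^1_0\sigma^1_1-g\sigma^3_0$ with $g\ge1$. Its ring energy is [18]
$$E_N=-\sum_{j=0}^{N-1}\big|g-e^{i\pi(2j+1)/N}\big|.$$
Deform the Fourier integral of $|g-e^{i\vartheta}|$ onto the branch cut $[0,1/g]$. Its $q$th coefficient, for $q\ge1$, is
$$-\frac1\pi\int_0^{1/g}t^{q-1}\sqrt{(g-t)(t^{-1}-g)}\,dt.$$
Summing the coefficients at multiples of $N$, with alternating signs, gives
$$e-\frac{E_N}N=\frac2\pi\int_0^{1/g}\frac{t^{N-1}}{1+t^N}\sqrt{(g-t)(t^{-1}-g)}\,dt. \tag{6.2}$$
For $g>1$ the chain has a unique gapped ground state [2, 18], and (6.2) is at least $cN^{-3/2}g^{-N}$ with $c>0$. By (6.1), neither the tails of $Z$ nor the relaxation error can decay faster than exponentially.

**One gapped ground state is not enough.** At $g=1$ we have $e=-4/\pi$, and (6.2) is at least $cN^{-2}$. Enlarge each site to $\mathbb C\oplus\mathbb C^2$. Let $o$ be the projection onto $\mathbb C^2$, which we call the occupied subspace. Define
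$$h=o_0o_1\big(h^{(1)}+4/\pi\big)+2(o_0-o_1)^2.$$

The occupations are conserved. A finite occupied run carries an open critical Ising chain. Its energy is at least $-\|h^{(1)}+4/\pi\|\geq-3$, since otherwise repeating its ground state would give an energy density below that of the critical chain. The two ends of the run cost $4$ in total. Thus the empty state is a TI ground state with gap $1$, and $e=0$.

The fully occupied ring has energy per site at most $-cN^{-2}$. By (6.1), no frustration-free decomposition has $\operatorname{tail}_0(Z,r)=o(r^{-2})$. So Assumption 2.2 cannot be weakened to the existence of a gapped TI ground state.

## 7. Conclusion and future work

A translation-invariant finite-range chain with finitely many gapped phases becomes frustration free after an exponentially local telescoping term is added. The proof transfers the convexification of [16, 22] from quadratic forms to operator inequalities. It gives exponential convergence of the semidefinite energy bounds and, for a single phase, exponential decay of sensitivity to distant perturbations.

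Two questions remain. Our constants are not effective, because the window length in Lemma 5.3 comes from compactness. It would be useful to bound them in terms of finite-volume data. The argument is also one-dimensional. It uses the split property, and Lemma 3.2 needs the volume of a region to grow only linearly with its radius. We do not know which hypotheses give a frustration-free decomposition in higher dimensions.
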